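\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\Nt}{\mathcal N_\theta}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sv}{\mathsf v}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
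\parskip=4pt

\title[The Barbasch--Vogan conjecture]{$K$-types and the Barbasch--Vogan conjecture for nonlinear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_\R$ be a connected semisimple Lie group with finite center, not assumed to be linear. We prove that the wave front cycle of an irreducible representation corresponds to its associated cycle. This was conjectured by Barbasch and Vogan, and proved for linear groups by Schmid and Vilonen. We also prove the analogous statement at every elliptic element. Along the way we establish, for all real nilpotent orbits, Vogan's conjecture relating Liouville measure to asymptotic $K$-types, and we show that the projections of these measures to $\fk$ are linearly independent.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G_\R$ be a connected semisimple Lie group with finite center and maximal compact subgroup $K_\R$. An irreducible Harish-Chandra module $X$ determines two combinations of nilpotent orbits. The associated cycle \cite{Vogan91} is algebraic: it is the support of $\gr X$, counted with multiplicities. The wave front cycle \cite{BV} is analytic: it is the leading singularity at the identity of the global character $\Theta_X$. Barbasch and Vogan conjectured that the Kostant--Sekiguchi correspondence carries one to the other.

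Schmid and Vilonen \cite{SV} proved this for linear groups, using characteristic cycles of sheaves on the flag variety, and their theorem has become a basic tool (see \cite{JLLMZ} for a recent use). We know of no published proof for nonlinear groups. That case is not a formal consequence of the linear one, since new orbits occur. For example, the orbit of the oscillator representation in rank at least two is not attached to any representation of $Sp(2n,\R)$. In this article we prove the conjecture with no linearity assumption, together with its analogue at every elliptic element.

Write $\fg=\fk+\fp$ for the complexified Cartan decomposition, $K$ for the complexification of $K_\R$, and $\Nt$ for the nilpotent cone in $\fp$. A $K$-orbit $\cO\subset\Nt$ corresponds to a real nilpotent orbit $\cO_\R\subset i\fg_\R$, which has a Liouville measure $\beta_\cO$ with Fourier transform $\widehat\beta_\cO$. The associated cycle is
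$$AC(X)=\sum_\cO m_\cO(X)\,\overline\cO,$$
and all of its orbits have the same dimension $d$. The associated variety $\cV_X$ of the annihilator of $X$ has dimension $2d$ (\cite[Thm.~8.4]{Vogan91}).

For $s\in K_\R$, let $\fg^s=\fk^s+\fp^s$ be the centralizer of $s$ and let $K_s$ be the identity component of its centralizer in $K$. Put $d_s=\frac12\dim(\cV_X\cap\fg^s)$. To each nilpotent $K_s$-orbit $\cQ\subset\fp^s$ of dimension $d_s$ we attach a complex number $m_\cQ(X,s)$. It is a normalized trace of $s$ on the Koszul homology of $\gr X$ (Definition \ref{def:m}).

\smallskip
\noindent{\bf Theorem A.} \emph{Let $X$ be an irreducible Harish-Chandra module for $G_\R$.}
\begin{enumerate}
\item \emph{As distributions on $\fg_\R$,}
$$\lim_{t\to0^+}t^d\,\Theta_X(\exp tY)=\sum_\cO m_\cO(X)\,\widehat\beta_\cO(Y).$$
\item \emph{More generally, for every $s\in K_\R$, as distributions on $\fg^s_\R$,}
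$$\lim_{t\to0^+}t^{d_s}\,\Theta_X(s\exp tY)=\sum_{\dim\cQ=d_s}m_\cQ(X,s)\,\widehat\beta_\cQ(Y).$$
\end{enumerate}
\smallskip

Part (1) is the conjecture. Part (2) appears to be new even for linear groups. It involves the character of Vogan's isotropy representation, where (1) sees only its dimension (Remark \ref{rem:isotropy}). For $s\neq1$ the sum may vanish, and then (2) only bounds the order of the singularity. The proof does not use \cite{SV}.

Our starting point is the method by which Mehdi, Pand\v zi\'c, Vogan and Zierau \cite{MPVZ} compared the Dirac index with the associated cycle. An invariant that depends only on $K$-types is a function on the equivariant $\mathrm K$-theory of $\Nt$. This group is built freely from the orbits, and it is generated by bundles on resolutions of orbit closures. On such a bundle, a count of degrees isolates the rank. We apply this method to the leading singularity of the $K$-character.

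Two further results are needed. Let $p:i\fg_\R\to i\fk_\R$ be the projection. Let $E_\lambda$ be the $K$-type of highest weight $\lambda$, and $\beta_{\lambda+\rho_c}$ the Liouville measure of the corresponding $K_\R$-orbit. Put $\phi_t(\xi)=\phi(t\xi)$.

\smallskip
\noindent{\bf Theorem B.} \emph{For every $K$-orbit $\cO\subset\Nt$ and every Schwartz function $\phi$ on $i\fk_\R$,
$$\lim_{t\to0^+}t^{\dim\cO}\sum_\lambda\big[\C[\overline\cO]:E_\lambda\big]\,\beta_{\lambda+\rho_c}(\phi_t)=\int_{\cO_\R}\phi(p\,\xi)\,d\beta_\cO(\xi).$$}

\noindent{\bf Theorem C.} \emph{The measures $p_*\beta_\cO$, with $\cO$ running over all $K$-orbits in $\Nt$, are linearly independent.}
\smallskip

Theorem B is a conjecture of Vogan. King \cite{King} treated even and minimal orbits, and Vergne \cite{Vergne98} proved it for complex groups. Related results on asymptotic $K$-characters of orbits are due to Bo\v zi\v cevi\'c, and we claim no priority for the restriction of this identity to regular elliptic elements. We use the K\"ahler structure of Kronheimer and Vergne, and control the boundary of the orbit by pluripotential theory. Theorem C is what allows us to recover the leading term of a character from its restriction to $K_\R$.

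Section \ref{sec:K} computes asymptotic $K$-types. Theorems C and B are proved in Sections \ref{sec:indep} and \ref{sec:liouville}, and Theorem A in Sections \ref{sec:char} and \ref{sec:proof}. Section \ref{sec:comp} contains a sample computation. A lemma on splines is proved in the appendix.

\noindent{\bf Notation.} Sections \ref{sec:K}--\ref{sec:liouville} will be applied to centralizers. In these sections $\fg_\R$ is therefore any reductive Lie algebra, and $K_\R$ is any compact connected group with Lie algebra $\fk_\R$ whose action on $\fg_\R$ integrates $\ad$. We identify $\fg$ with $\fg^*$ by an invariant form $B$ that is negative definite on $\fk_\R$, positive definite on $\fp_\R$, and makes them orthogonal. A bar on an element of $\fg$ is conjugation with respect to $\fg_\R$, and $|Y|^2=-B(Y,\theta\bar Y)$.

Each orbit $\cO$ contains an element $x$ of a standard triple $\{x,h,y\}$ with $h\in i\fk_\R$ and $y=\bar x$. We let $\cO_\R$ be the real orbit through $\frac12(x-y-h)$. This is the Kostant--Sekiguchi bijection \cite{Sekiguchi}, and $\dim_\R\cO_\R=2\dim\cO$.

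A real orbit of dimension $2d$ has the symplectic form $\Omega_\xi([Y,\xi],[Y',\xi])=-i\xi([Y,Y'])$ and the Liouville measure $|\Omega/2\pi|^d/d!$. For nilpotent orbits this is a tempered measure on $i\fg_\R$ \cite{Rao}. The Fourier transform of a measure $\beta$ is $\widehat\beta(Y)=\int e^{\xi(Y)}d\beta(\xi)$. If $\xi\in i\fg_\R$ is nilpotent, then $B(\xi,\xi)=0$, so
\begin{equation*}\tag{$*$}
|\xi|=\sqrt2\,|p\,\xi|.
\end{equation*}

Fix a maximal torus $T\subset K$. Let $E$ be the real span of its weights, $W$ the Weyl group of $K$, and $\Delta_c^+$ a positive system, with $N$ elements and half sum $\rho_c$. The Weyl dimension polynomial is $P_K$.

\section{Associated cycles and asymptotic $K$-types}\label{sec:K}

By a \emph{module} we mean a finitely generated $(S(\fp),K)$-module supported in $\Nt$. Its $K$-multiplicities are finite, since the invariant functions on $\Nt$ are constant. They depend only on the class of the module in the Grothendieck group $\mathrm K^K(\Nt)$. If $\cO$ is open in the support of $M$, we write $m_\cO(M)$ for the multiplicity of $M$ along $\cO$. It is zero when $\cO$ is not in the support.

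For each orbit $\cO$ choose the triple so that $h$ lies in $i\ft_\R$ and is antidominant. Grade $\fg$ by $\ad h$. Let $R\subset K$ be the parabolic subgroup with Lie algebra $\fk_{\geq0}$, and let $L=K^h$. Denote by $W_L$, $\Delta_L^+$ and $N_L$ the Weyl group of $L$, its positive roots and their number. Put $V=\fp_{\geq2}$. The map
$$\pi:\widetilde\cO=K\times_RV\longrightarrow\overline\cO$$
is proper and is an isomorphism over $\cO$ (\cite[\S4]{MPVZ}). Let $\Gamma$ be the multiset of weights of $V^*$. All of them are negative on $h$, and
\begin{equation}\label{eqn:dim}
\dim\cO=N-N_L+\#\Gamma .
\end{equation}
A virtual representation $\sigma$ of $L$ defines a virtual bundle on $\widetilde\cO$. Write $[\cO,\sigma]\in\mathrm K^K(\Nt)$ for the alternating sum of its direct images.

\begin{Prop}[{\cite[\S\S1,4]{MPVZ}}]\label{prop:span}
If $M$ is a module with support $\mathcal Y$, then $[M]=\sum_{\cO\subset\mathcal Y}[\cO,\sigma_\cO]$ for some virtual representations $\sigma_\cO$. When $\cO$ is open in $\mathcal Y$, we have $\dim\sigma_\cO=m_\cO(M)$.
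\end{Prop}
\begin{proof}
By homotopy invariance $\mathrm K^K(\widetilde\cO)=\mathrm{Rep}(L)$, and restriction to the open subset $\cO$ is surjective. So if $\cO$ is open in $\mathcal Y$, we may subtract a class $[\cO,\sigma_\cO]$ from $[M]$ and be left with a class coming from $\mathcal Y\smallsetminus\cO$. Now use induction on the number of orbits.
\end{proof}

For a smooth function $\phi$ on $i\fk_\R$, set
$$F_\phi(\lambda)=P_K(\lambda)\int_{K_\R}\phi(k\lambda)\,dk,\qquad\lambda\in E .$$
This function is alternating under $W$, and it is Schwartz when $\phi$ is. It equals $\beta_\lambda(\phi)$ for regular dominant $\lambda$, and $F_{\phi_t}(\lambda)=t^{-N}F_\phi(t\lambda)$. For a virtual $K$-module $M$ whose multiplicities grow at most polynomially, define
$$\nu_M(\phi)=\sum_\lambda[M:E_\lambda]\,F_\phi(\lambda+\rho_c),\qquad \Theta^K_M=\sum_\lambda[M:E_\lambda]\,\mathrm{ch}\,E_\lambda .$$
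Kirillov's formula says that near $0$ in $\fk_\R$,
\begin{equation}\label{eqn:kirillov}
\widehat\nu_M(Y)=j(Y)^{1/2}\,\Theta_M^K(\exp Y),
\end{equation}
where $j$ is the Jacobian of $\exp$.

For $u\in\R^\Gamma$ write $u\Gamma=\sum u_\gamma\gamma$. Let $\partial_L$ be the product of the directional derivatives $\partial_\alpha$, $\alpha\in\Delta_L^+$. Define a tempered distribution by
\begin{equation}\label{eqn:nu}
\nu_\cO(\phi)=\frac1{|W_L|}\int_{\R_{\geq0}^\Gamma}(\partial_LF_\phi)(u\Gamma)\,du .
\end{equation}

\begin{Prop}\label{prop:asymp}
Let $M$ be a module whose support has dimension at most $d$. Its $K$-multiplicities grow at most polynomially, and for every Schwartz function $\phi$,
$$\lim_{t\to0^+}t^d\,\nu_M(\phi_t)=\sum_{\dim\cO=d}m_\cO(M)\,\nu_\cO(\phi).$$
\end{Prop}
\begin{proof}
By Proposition \ref{prop:span} it is enough to treat the class $[\cO,\sigma]$, with $\sigma$ irreducible of highest weight $\lambda$ and $d=\dim\cO$. As a virtual $K$-module, this class is the Euler characteristic of $\sigma\otimes S(V^*)$ on $K/R$. The Borel--Weil--Bott theorem gives polynomial growth and
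\begin{equation}\label{eqn:bott}
\nu_{[\cO,\sigma]}(\phi)=\sum_{a\in\mathbb N^\Gamma}F_\phi(\lambda+\rho_c+a\Gamma).
\end{equation}
Since $\Gamma$ is stable under $W_L$ and $F_\phi$ is alternating, we may average over $W_L$:
$$\nu_{[\cO,\sigma]}(\phi_t)=\frac{t^{-N}}{|W_L|}\sum_a\sum_{w\in W_L}\sgn(w)\,F_\phi\big(t\,a\Gamma+t\,w(\lambda+\rho_c)\big).$$
By Weyl's character formula, the Taylor series of $\sum_w\sgn(w)e^{w(\lambda+\rho_c)}$ begins with $\dim\sigma\prod_{\alpha\in\Delta_L^+}\alpha$. The inner sum is therefore
$$t^{N_L}\dim\sigma\,(\partial_LF_\phi)(t\,a\Gamma)+O\big(t^{N_L+1}(1+|ta|)^{-k}\big)$$
for every $k$. Multiply by $t^d$ and use \eqref{eqn:dim}. Up to an error $O(t)$, we obtain $\dim\sigma$ times a Riemann sum for \eqref{eqn:nu}.
\end{proof}

\section{Linear independence}\label{sec:indep}

\begin{Thm}\label{thm:indep}
The distributions $\nu_\cO$ are linearly independent.
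\end{Thm}

The plan is to turn a relation among the $\nu_\cO$ into a relation among fundamental classes in equivariant Borel--Moore homology, with complex coefficients. There we use the following homological form of \cite[Theorem B]{MPVZ}.

\begin{Lem}\label{lem:free}
The classes $[\overline\cO]$ are linearly independent in $H^K_*(\Nt)$.
\end{Lem}
\begin{proof}
The equivariant homology of the orbit $K\cdot x$ is an even shift of the cohomology of the classifying space of $K^x$, so it vanishes in odd degrees. By induction the same holds for every locally closed union of orbits. The long exact sequences therefore break up, and $H_*^K(\mathcal Y)\to H_*^K(\Nt)$ is injective for every closed $K$-stable $\mathcal Y$.

Given a nontrivial relation, let $\mathcal Y$ be the union of the closures of the orbits that occur in it. The relation holds in $H^K_*(\mathcal Y)$. Restricting it to an open orbit of $\mathcal Y$ gives a contradiction.
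\end{proof}

Let $S(E)$ denote the complexified symmetric algebra. It acts on distributions on $E$ by differentiation. It also acts on $H^T_*(\Nt)$, if we identify a weight $\gamma$ with the Chern class of the character $-\gamma$.

The nonzero weights of $\fp$ cut $E^*$ into chambers. For a chamber $C$, let $V_C\subset\Nt$ be the sum of the weight spaces of $\fp$ whose weights are negative on $C$. Call a $T$-stable subspace $V\subset\fp$ \emph{pointed} if it lies in some $V_C$. For such $V$, with $\Gamma$ the weights of $V^*$, put
$$\sT_V(f)=\int_{\R_{\geq0}^\Gamma}f(u\Gamma)\,du .$$
If $V'\subset V$ is $T$-stable and $P$ is the product of the weights of $(V/V')^*$, then
\begin{equation}\label{eqn:rel}
P\cdot\sT_V=\sT_{V'}\qquad\text{and}\qquad P\cdot[V]=[V'].
\end{equation}

\begin{Lem}\label{lem:cl}
There is an $S(E)$-linear map $\cl$, from the module generated by the $\sT_V$ to $H^T_*(\Nt)$, with $\cl(\sT_V)=[V]$ for all pointed $V$.
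\end{Lem}
\begin{proof}
The multiset of nonzero weights of $\fp$ has the form $\Sigma\cup-\Sigma$. Let $\epsilon(C)$ be the product of the signs on $C$ of the members of $\Sigma$. Then $\epsilon(C)\sT_{V_C}$ is the distribution called $\sT_C$ in the appendix.

By Theorem \ref{thm:spline}, all relations among the $\sT_C$ follow from the relations $\Pi_H(\sT_C-\sT_{C'})=0$. Here $C$ and $C'$ are adjacent along a hyperplane $H$, and $\Pi_H$ is the product of the members of $\Sigma$ vanishing on $H$. The classes $\epsilon(C)[V_C]$ satisfy these relations. Indeed, $\Pi_H\,\epsilon(C)[V_C]$ and $\Pi_H\,\epsilon(C')[V_{C'}]$ both equal $[V_C\cap V_{C'}]$, multiplied by the signs of the remaining members of $\Sigma$.

Thus $\cl(\sT_{V_C})=[V_C]$ defines a linear map. Its value on the other $\sT_V$ is given by \eqref{eqn:rel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Write $\Pi_L$ and $\Pi_K$ for the products of the positive roots of $L$ and $K$. For each orbit the space $V=\fp_{\geq2}$ is pointed, and
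$$\nu_\cO(\phi)=\pm|W_L|^{-1}(\Pi_L\sT_V)(F_\phi).$$
Suppose that $\sum c_\cO\nu_\cO=0$. Take for $\phi$ an invariant polynomial times $e^{-|\xi|^2}$. By Chevalley's theorem, $F_\phi$ runs through all alternating polynomials times $e^{-|\lambda|^2}$. These are dense among alternating Schwartz functions. Hence
$$\sum_\cO\pm\frac{c_\cO}{|W_L|}\sum_{w\in W}\sgn(w)\,(w\Pi_L)\,\sT_{wV}=0,$$
where $L$, $V$ and the sign depend on $\cO$. By Lemma \ref{lem:cl}, the same relation holds with $[wV]$ in place of $\sT_{wV}$.

The module $H^T_*(\widetilde\cO)\simeq H_*^T(K/R)$ is free over $S(E)$. The localization formula on $K/R$ therefore holds in it once denominators are cleared. Pushing forward by $\pi$, we get
$$\Pi_K\,[\overline\cO]=\pm\frac1{|W_L|}\sum_{w\in W}\sgn(w)\,(w\Pi_L)\,[wV].$$
Consequently $\Pi_K\sum\pm c_\cO[\overline\cO]=0$ in
$$H^T_*(\Nt)=S(E)\otimes_{S(E)^W}H^K_*(\Nt).$$
Now $\Pi_K$ belongs to a basis of $S(E)$ over $S(E)^W$. So $\sum\pm c_\cO[\overline\cO]=0$ in $H^K_*(\Nt)$, and Lemma \ref{lem:free} shows that every $c_\cO$ vanishes.
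\end{proof}

\section{Liouville measures}\label{sec:liouville}

\begin{Thm}\label{thm:liouville}
For every orbit $\cO$ we have $p_*\beta_\cO=\nu_\cO$.
\end{Thm}

Together with Proposition \ref{prop:asymp} this gives Theorem B, and together with Theorem \ref{thm:indep} it gives Theorem C. For the zero orbit both sides are the Dirac measure. So assume that $d=\dim\cO>0$, and put $n=d-1$.

Consider the smooth projective variety $Z=K\times_R\mathbb P(V)$, of dimension $n$. It contains $Z^\circ=\mathbb P(\cO)$ as a dense open subset. Let $\mathcal L$ be the pullback to $Z$ of the hyperplane bundle on $\mathbb P(\fp)$. We use $d^c=\frac i{2\pi}(\bar\partial-\partial)$.

Suppose $\kappa>0$ is a smooth $K_\R$-invariant function on $\cO$ with $\kappa(z\zeta)=|z|\kappa(\zeta)$ for $z\in\C^\times$. Set
$$\eta_\kappa=d^c\log\kappa,\qquad\omega_\kappa=d\eta_\kappa,\qquad\mu_\kappa(Y)=-2\pi i\,\eta_\kappa(Y_\cO)\quad(Y\in\fk_\R),$$
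where $Y_\cO(\zeta)=[Y,\zeta]$. The form $\eta_\kappa$ has integral one on each circle $\{e^{i\vartheta}\zeta\}$. Both $\omega_\kappa$ and $\mu_\kappa$ descend to $Z^\circ$. They are the Chern form of a metric on $\mathcal L$ and its moment map, with values in $i\fk_\R$. For $\kappa_0(\zeta)=|\zeta|$ we call them $\omega_0$ and $\mu_0$. These two extend smoothly to $Z$, and $\omega_0\geq0$.

The next lemma is a form of the main theorem of \cite{Vergne98}.

\begin{Lem}\label{lem:flat}
$\displaystyle\nu_\cO(\phi)=\int_0^\infty r^{n}\int_Z\phi(r\mu_0)\,\frac{\omega_0^n}{n!}\,dr$.
\end{Lem}
\begin{proof}
For $l\geq0$, the Euler characteristic $U_l$ of $\mathcal L^l$ on $Z$ is that of $S^l(V^*)$ on $K/R$. So $\nu_{U_l}$ is the part of \eqref{eqn:bott} with $\lambda=0$ and $\sum a_\gamma=l$. The computation in Proposition \ref{prop:asymp} shows that, for every smooth $\phi$,
$$\lim_{l\to\infty}l^{-n}\nu_{U_l}(\phi_{1/l})=\nu'(\phi):=\frac1{|W_L|}\int_{u\geq0,\ \sum u_\gamma=1}(\partial_LF_\phi)(u\Gamma)\,du' .$$
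Here $du'$ is normalized by the lattice, so that $\nu_\cO(\phi)=\int_0^\infty r^n\nu'(\phi_r)\,dr$.

Take $\phi(\xi)=e^{\xi(Y)}$. By \eqref{eqn:kirillov} and the equivariant Riemann--Roch formula (\cite[Ch.~8]{BGV}),
$$\widehat{\nu'}(Y)=\lim_{l\to\infty}l^{-n}\tr\big(\exp(Y/l)\,|\,U_l\big)=\int_Ze^{\mu_0(Y)}\,\frac{\omega_0^n}{n!}.$$
Hence $\nu'$ is the image of $\omega_0^n/n!$ under $\mu_0$.
\end{proof}

The link with the real orbit is the following known result.

\begin{Thm}[\cite{Kronheimer,Swann,Vergne95}; see \cite{Brylinski}]\label{thm:KV}
Let $\cO^\C$ be the complex adjoint orbit containing $\cO$. There is a smooth, positive, strictly plurisubharmonic, $K_\R$-invariant function $\kappa$ on $\cO^\C$ with $\kappa(z\zeta)=|z|\kappa(\zeta)$, and there is a $K_\R\times\R_{>0}$-equivariant diffeomorphism $\sv:\cO\to\cO_\R$, with these properties:
\begin{enumerate}
\item[(i)] $\sv^*\Omega=\pm2\pi\,dd^c\kappa$ on $\cO$;
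\item[(ii)] the $\fp$-component of $\sv(\zeta)$ is $\frac12(\zeta-\bar\zeta)$;
\item[(iii)] $\sv(x)=\frac12(x-y-h)$.
\end{enumerate}
\end{Thm}

The function $\kappa$ is a multiple of the potential of Kronheimer's hyperk\"ahler metric. If $(A_1,A_2,A_3)$ is the hyperk\"ahler moment map, so that $\zeta=A_2+iA_3$, then $\sv=A_2\pm iA_1$. The sign is fixed by (iii).

From now on $\kappa$ is this function. On $\cO$ we have
\begin{equation}\label{eqn:cone}
dd^c\kappa=d(\kappa\eta_\kappa)=d\kappa\wedge\eta_\kappa+\kappa\,\omega_\kappa .
\end{equation}
In particular $\omega_\kappa>0$ on $Z^\circ$. Up to sign, both $p\circ\sv$ and $\kappa\mu_\kappa$ are moment maps for $\sv^*\Omega$, and both are homogeneous of degree one. So they agree up to sign. At the point $x$ both are negative on $h$, since $\mu_\kappa(h)=-2$ there. Therefore
\begin{equation}\label{eqn:moment}
p\circ\sv=\kappa\,\mu_\kappa .
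\end{equation}

\begin{Lem}\label{lem:bounded}
The map $\mu_\kappa$ and the function $u=\log(\kappa/\kappa_0)$ are bounded on $Z^\circ$.
\end{Lem}
\begin{proof}
In the normalization of the closure of $\cO^\C$, the complement of $\cO^\C$ has codimension at least two. So $\kappa$ extends to a plurisubharmonic function there \cite{GR}, and it is locally bounded above. By homogeneity, $\kappa\leq C\kappa_0$.

For $Y\in\fk_\R$ and $\zeta\in\cO$, the function $t\mapsto\log\kappa(\exp(itY)\zeta)$ is convex, because $\log\kappa$ is plurisubharmonic on $\cO$ and invariant. It is at most a constant plus $\|\ad Y\|\,|t|$. Hence its derivative at $0$ has absolute value at most $\|\ad Y\|$. That absolute value is $|\mu_\kappa(Y)|$, so $\mu_\kappa$ is bounded.

Finally, $(*)$, property (ii) and $B(\zeta,\zeta)=0$ give $|p\,\sv(\zeta)|=|\zeta|/\sqrt2$. Now \eqref{eqn:moment} shows that $\kappa\geq c\kappa_0$ for some $c>0$.
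\end{proof}

For torus actions, a statement like the next one is proved by Berman and Witt Nystr\"om \cite{BW}. We give a direct argument.

\begin{Lem}\label{lem:compare}
The image of $\omega_\kappa^n$ under $\mu_\kappa$ equals the image of $\omega_0^n$ under $\mu_0$.
\end{Lem}
\begin{proof}
If $n=0$ then $\kappa/\kappa_0$ is constant, so assume $n>0$. Fix $Y\in\fk_\R$. For $0\leq t\leq1$, let $\eta_t$ and $\omega_t\geq0$ be the forms attached to $\kappa_0e^{tu}$, and let $f_t=\eta_t(Y_\cO)$. The $f_t$ are uniformly bounded by Lemma \ref{lem:bounded}. It suffices to show that $\int_{Z^\circ}f_t^k\omega_t^n$ has the same value at $t=0$ and $t=1$, for all $k\geq0$.

Invariance gives $\iota_Y\omega_t=-df_t$. Contracting the identity $d^cu\wedge\omega_t^n=0$ with $Y$ then gives $\dot f_t\,\omega_t^n=n\,df_t\wedge d^cu\wedge\omega_t^{n-1}$. Hence
\begin{equation}\label{eqn:exact}
\frac d{dt}\big(f_t^k\omega_t^n\big)=n\,d\big(f_t^k\,d^cu\wedge\omega_t^{n-1}\big)\quad\text{on }Z^\circ .
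\end{equation}

We must rule out a boundary term. Since $u$ is bounded, it extends to a bounded $\omega_0$-plurisubharmonic function on $Z$. By Bedford--Taylor theory (see \cite{GZ}), $\omega_t^{n-1}$ extends to a closed positive current on $Z$ in the cohomology class of $\omega_0^{n-1}$. Suppose that $-b\leq v\leq0$ and $dd^cv+a\omega_0\geq0$, with $a>0$. Integration by parts gives
\begin{equation}\label{eqn:energy}
\int dv\wedge d^cv\wedge\omega_t^{n-1}\leq b\int(dd^cv+a\omega_0)\wedge\omega_t^{n-1}=ab\int_Z\omega_0^n .
\end{equation}

Choose homogeneous polynomials $g_i$, of a common degree $e$, that cut out $\overline\cO\smallsetminus\cO$ in $\overline\cO$. Put $\psi=\log\sum|g_i|^2-2e\log\kappa_0$, scaling the $g_i$ so that $\psi\leq0$. Then $dd^c\psi\geq-2e\,\omega_0$, and $\psi=-\infty$ exactly on $Z\smallsetminus Z^\circ$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ near $(-\infty,-1]$ and to $1$ near $[0,\infty)$. The functions $\chi_j=\chi(\psi/j)$ have compact support in $Z^\circ$ and increase to $1$.

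Apply \eqref{eqn:energy} to $v=\max(\psi/j,-1)$ and to $v=u-\sup u$. The Cauchy--Schwarz inequality yields
$$\int\big|d\chi_j\wedge d^cu\wedge\omega_t^{n-1}\big|=O(j^{-1/2}),$$
uniformly in $t$. By \eqref{eqn:exact} and Stokes' theorem,
$$\int\chi_jf_1^k\omega_1^n-\int\chi_jf_0^k\omega_0^n\longrightarrow0 .$$
The case $k=0$ shows that $\omega_1^n$ has finite mass. Dominated convergence then finishes the proof for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
By Theorem \ref{thm:KV}(i) and \eqref{eqn:cone}, the measure $\beta_\cO$ pulls back to $\kappa^nd\kappa\wedge\eta_\kappa\wedge\omega_\kappa^n/n!$. Using \eqref{eqn:moment} and integrating over the circles, we find
$$(p_*\beta_\cO)(\phi)=\int_0^\infty r^n\int_{Z^\circ}\phi(r\mu_\kappa)\,\frac{\omega_\kappa^n}{n!}\,dr .$$
Now apply Lemmas \ref{lem:compare} and \ref{lem:flat}.
\end{proof}

\section{Characters near an elliptic element}\label{sec:char}

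We return to $G_\R$ and $X$, and fix $s\in K_\R$. The element $s$ lies in a maximal torus, hence in $K_s$. The preceding sections apply to the pair $(\fg^s,K_s)$. This section follows ideas of \cite{BV}. We include proofs because we need them at $s$ and for nonlinear groups.

The distribution $\Theta_X$ is invariant under conjugation, and it is killed by the invariant differential operators coming from the annihilator of $X$. So its wave front set at $g$ lies in $\cV_X\cap\fg^g$. In view of $(*)$, we may pull $\Theta_X$ back to $K_\R$. Near $0$ we may also pull it back along $Y\mapsto s\exp Y$, both to $\fg_\R^s$ and to $\fk_\R^s$. These operations are compatible with one another.

The pullback to $K_\R$ is $\Theta^K_X$ (see \cite{DHV}). Indeed, integrating $\Theta_X(kg)$ against the conjugate character of a $K$-type gives the trace of $g$ on the isotypic component, divided by the dimension of the $K$-type. At $g=1$ this is the multiplicity.

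We use Harish-Chandra's descent and regularity theorems in the following form (\cite{Varadarajan}). There is an invariant analytic function $J$ near $0$ in $\fg^s_\R$, with $J(0)=1$, such that
$$\Theta_s(Y)=J(Y)\,\Theta_X(s\exp Y)$$
is an eigendistribution of the Laplacian $\square$ of $B|_{\fg^s}$ and is a locally integrable function. Let $D$ be the discriminant of $\fg^s$. Near $0$ in each Cartan subalgebra, on each component of the regular set, $|D|^{1/2}\Theta_s$ is the restriction of an entire function. The function $|D|^{-1/2}$ is locally integrable.

\begin{Prop}\label{prop:lead}
There are complex numbers $b_\cQ$ such that, in $L^1_{\rm loc}(\fg_\R^s)$,
$$\lim_{t\to0^+}t^{d_s}\Theta_s(tY)=\sum_{\dim\cQ=d_s}b_\cQ\,\widehat\beta_\cQ(Y).$$
\end{Prop}
\begin{proof}
We may assume that $\Theta_s\neq0$. Up to conjugacy only finitely many entire functions occur above. Let $k$ be the lowest degree that appears in their Taylor series, and put $r=\frac12\deg D-k$. Then $t^r\Theta_s(tY)$ converges on the regular set to a nonzero invariant function $\Theta^0$, homogeneous of degree $-r$.

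Let $\chi$ be a cutoff function equal to $1$ near $0$. The functions $t^r(\chi\Theta_s)(tY)$ are bounded by a multiple of $|D(Y)|^{-1/2}|Y|^k$. So they converge to $\Theta^0$ both in $L^1_{\rm loc}$ and as tempered distributions.

Write $\Theta^0=\widehat\varrho$, so that $\varrho(\phi_t)=t^{-r}\varrho(\phi)$. Near any direction outside $\cV_X\cap\fg^s$, the Fourier transform of $\chi\Theta_s$ decreases rapidly once the support of $\chi$ is small enough. Rescaling shows that $\varrho$ is supported in $\cV_X\cap i\fg_\R^s$. This set is a finite union of nilpotent orbits, each of dimension at most $2d_s$.

Let $\cQ_\R$ be an orbit that is open in the support of $\varrho$, and let $\xi\in\cQ_\R$. Restrict $\varrho$ to the Slodowy slice at $\xi$. Near $\xi$ the result is a finite combination of derivatives of the Dirac measure at $\xi$, while $\beta_\cQ$ restricts to a nonzero multiple of that measure. Dilations, corrected by the one-parameter subgroup from the standard triple of $\xi$, act linearly on the slice with positive weights. Since $\beta_\cQ(\phi_t)=t^{-\dim\cQ}\beta_\cQ(\phi)$, it follows that $r\leq\dim\cQ$. Equality holds only if no derivative occurs, that is, only if $\varrho$ is a multiple of $\beta_\cQ$ near $\cQ_\R$.

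In particular $r\leq d_s$. If $r<d_s$, take all $b_\cQ=0$. If $r=d_s$, subtract from $\varrho$ the appropriate multiples of the $\beta_\cQ$ with $\dim\cQ=d_s$. The remainder has the same homogeneity and is supported on smaller orbits. By the preceding paragraph it is zero.
\end{proof}

\begin{Prop}\label{prop:restrict}
As distributions on $\fk^s_\R$,
$$\lim_{t\to0^+}t^{d_s}\Theta_X^K(s\exp tY)=\sum_{\dim\cQ=d_s}b_\cQ\,\widehat{p_*\beta_\cQ}(Y).$$
\end{Prop}
\begin{proof}
Let $u_t(Y)=t^{d_s}\Theta_s(tY)$, and let $u_0$ be the limit. Write $\square=\Delta_\fp-\Delta_\fk$ in terms of the Euclidean Laplacians of $\fp^s_\R$ and $\fk^s_\R$. Then $\square u_t=t^2c\,u_t$ for a constant $c$. For $f\in C_c^\infty(\fk_\R^s)$ and $Y'\in\fp^s_\R$, put
$$v_t(Y')=\int u_t(Y+Y')f(Y)\,dY .$$
The function $\Delta_\fp^jv_t$ is obtained by replacing $f$ with $(\Delta_\fk+t^2c)^jf$. So $\Delta_\fp^jv_t\to\Delta_\fp^jv_0$ in $L^1_{\rm loc}$, for every $j$. By elliptic regularity the $v_t$ are smooth and $v_t(0)\to v_0(0)$.

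The number $v_t(0)$ is the value on $f$ of the restriction of $u_t$ to $\fk^s_\R$. By $(*)$, the restriction of $\widehat\beta_\cQ$ is $\widehat{p_*\beta_\cQ}$. Since $J(0)=1$, the proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $M=\gr X$ for a good filtration, and let $\fp'$ be the $s$-stable complement of $\fp^s$ in $\fp$. The Koszul homology groups $\mathrm{Tor}_i^{S(\fp')}(M,\C)$ are finitely generated graded $(S(\fp^s),K_s)$-modules. They are supported in $\cV_X\cap\fp^s$, which has dimension at most $d_s$. The element $s$ commutes with both actions. Let $M_{i,z}$ be its $z$-eigenspace in the $i$th group.

\begin{Def}\label{def:m}
For a nilpotent $K_s$-orbit $\cQ\subset\fp^s$ of dimension $d_s$, put
$$m_\cQ(X,s)=\frac1{\det(1-s\,|\,\fp')}\sum_{i,z}(-1)^i\,z\;m_\cQ(M_{i,z}).$$
\end{Def}

For $s=1$ this is the multiplicity in the associated cycle, and $d_s=d$. So part (1) of Theorem A is a special case of part (2).

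\begin{proof}[Proof of Theorem A]
For $0<q<1$, write $\Theta_M(q,k)=\sum_lq^l\tr(k\,|\,M_l)$ for the graded character, and similarly for the $M_{i,z}$. The Koszul complex gives, for $Y\in\fk^s_\R$,
$$\det(1-q\,s\exp Y\,|\,\fp')\;\Theta_M(q,s\exp Y)=\sum_{i,z}(-1)^iz\,\Theta_{M_{i,z}}(q,\exp Y).$$

Let $q\to1$. Multiplicities grow at most polynomially, so each graded character converges as a distribution to the ungraded one. Near $Y=0$ the map $(k,Y)\mapsto k\,s\exp(Y)k^{-1}$ is a submersion to $K_\R$. The convergence of invariant distributions therefore survives the pullback to $\fk_\R^s$. Thus, near $0$,
$$\Theta^K_X(s\exp Y)=\det(1-s\exp Y\,|\,\fp')^{-1}\sum_{i,z}(-1)^iz\,\Theta^{K_s}_{M_{i,z}}(\exp Y).$$

Apply \eqref{eqn:kirillov} and Proposition \ref{prop:asymp} to each $M_{i,z}$. We obtain
$$\lim_{t\to0^+}t^{d_s}\Theta^K_X(s\exp tY)=\sum_{\dim\cQ=d_s}m_\cQ(X,s)\,\widehat\nu_\cQ(Y).$$
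By Proposition \ref{prop:restrict} and Theorem \ref{thm:liouville}, the same limit is $\sum b_\cQ\widehat\nu_\cQ$. Theorem \ref{thm:indep} now gives $b_\cQ=m_\cQ(X,s)$. Substituting in Proposition \ref{prop:lead}, and using $J(0)=1$, proves the theorem.
\end{proof}

\begin{Rem}\label{rem:isotropy}
Suppose that $x\in\cQ\subset\cO$, with $\cO$ open in the support of $M$. Let $\tau_x$ be the isotropy representation of $K^x$ from \cite{Vogan91}. Then
$$m_\cQ(X,s)=\frac{\tr\tau_x(s)}{\det\big(1-s\,|\,(T_x\cO/T_x\cQ)^*\big)}.$$
Indeed, near $x$ the module $M$ is filtered by vector bundles on $\cO$ whose fibers add up to $\tau_x$. The orbit $\cO$ meets $\fp^s$ cleanly, and $\cQ$ is the component of the intersection through $x$. The Koszul homology of each bundle is its fiber tensored with the exterior algebra of the kernel of $\fp'\to(T_x\cO/T_x\cQ)^*$. Taking the alternating trace of $s$ gives the formula.
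\end{Rem}

\section{Computations: the oscillator representation}\label{sec:comp}

Theorem \ref{thm:liouville} gives a closed formula on the regular part of $\ft_\R$. For $\phi(\xi)=e^{\xi(Y)}$ we have
$$F_\phi(\lambda)=\Pi_K(Y)^{-1}\sum_{w\in W}\sgn(w)e^{w\lambda(Y)}.$$
Insert the factor $e^{-\varepsilon\sum u_\gamma}$ in \eqref{eqn:nu} and let $\varepsilon\to0$. At an element $Y\in\ft_\R$ that is regular in $\fg$, this gives
\begin{equation}\label{eqn:closed}
\widehat\beta_\cO(Y)=\sum_{w\in W/W_L}\ \prod_{\alpha\in\Delta_c^+\smallsetminus\Delta_L^+}\frac1{(w\alpha)(Y)}\ \prod_{\gamma\in\Gamma}\frac{-1}{(w\gamma)(Y)} .
\end{equation}

As a check on signs and normalizations, let $G_\R$ be the metaplectic group of rank $n$. Let $X$ be the even oscillator representation, with $K$-types $\det^{1/2}\otimes S^{2l}(\C^n)$. On regular elements of the compact torus, with eigenvalues $z_j$,
$$\Theta_X=\tfrac12\,{\det}^{1/2}\Big(\prod_j(1-z_j)^{-1}+\prod_j(1+z_j)^{-1}\Big).$$
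The associated cycle is the closure of a minimal orbit $\cO$, with multiplicity one, and $\Gamma=\{2\varepsilon_1\}$. With $y_j=\varepsilon_j(Y)$, formula \eqref{eqn:closed} reads
$$\widehat\beta_\cO(Y)=\sum_i\frac{-1}{2y_i\prod_{j\neq i}(y_i-y_j)}=\frac1{2\prod_j(-y_j)} .$$
This is the limit of $t^n\Theta_X(\exp tY)$.

Next let $s$ lie over $\mathrm{diag}(1_a,-1_b)$, with $a>b$. Then $\fg^s=\mathfrak{sp}(2a)\times\mathfrak{sp}(2b)$ and $d_s=a$. The only orbit $\cQ$ that contributes is a minimal orbit of the first factor. Its normal space in $\cO$ has dimension $b$, and $s$ acts on it by $-1$. Remark \ref{rem:isotropy} gives $m_\cQ(X,s)=2^{-b}\det^{1/2}(s)$. The character formula gives
$$\lim_{t\to0^+}t^a\,\Theta_X(s\exp tY)=2^{-b}\,{\det}^{1/2}(s)\cdot\frac1{2\prod_{j\leq a}(-y_j)},$$
as Theorem A(2) predicts.

\appendix
\section{}

The result below is close to the description of spaces of splines by De Concini, Procesi and Vergne \cite{DPV}. We give a direct proof by deletion and restriction.

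Let $E$ be a real vector space and $\Sigma$ a finite multiset of nonzero vectors in $E$. Fix a finite arrangement of linear hyperplanes in $E^*$ that contains $\gamma^\perp$ for each $\gamma\in\Sigma$. For a hyperplane $H$ of the arrangement, let $\Pi_H$ be the product of the members of $\Sigma$ vanishing on $H$.

Put $\sH_\gamma(f)=\int_0^\infty f(u\gamma)\,du$. For a chamber $C$, let $\epsilon_\gamma$ be the sign of $\gamma$ on $C$, and let $\sT_C$ be the convolution of the distributions $\epsilon_\gamma\sH_{\epsilon_\gamma\gamma}$, $\gamma\in\Sigma$. Applying $\partial_\gamma$ removes the factor belonging to $\gamma$, whatever its sign.

Let $\cA(\Sigma)$ be the $S(E)$-module with one generator $[C]$ for each chamber, and with the relations $\Pi_H([C]-[C'])=0$ for $C$ and $C'$ adjacent along $H$. The $\sT_C$ satisfy these relations.

\begin{Thm}\label{thm:spline}
The map $[C]\mapsto\sT_C$, from $\cA(\Sigma)$ to distributions on $E$, is injective.
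\end{Thm}
\begin{proof}
We use induction on $\#\Sigma$. If $\Sigma$ is empty, all generators are equal and $\sT_C$ is the Dirac measure, so the statement is clear.

Otherwise choose $\gamma\in\Sigma$, and put $H_0=\gamma^\perp$ and $\Sigma'=\Sigma\smallsetminus\{\gamma\}$. Keep the same arrangement for $\Sigma'$. The surjection $\cA(\Sigma)\to\cA(\Sigma')$ sending $[C]$ to $[C]$ corresponds to $\partial_\gamma$ on distributions.

Suppose $a\in\cA(\Sigma)$ gives the zero distribution. By induction its image in $\cA(\Sigma')$ vanishes. Comparing the two presentations, we get
$$a=\sum_DP_D\,k_D,\qquad k_D=\frac{\Pi_{H_0}}\gamma\,\big([D^+]-[D^-]\big),\quad P_D\in S(E).$$
Here $D$ runs over the chambers of the arrangement induced on $H_0$, and $D^\pm$ are the two chambers adjacent to $D$, with $\gamma>0$ on $D^+$. Note that $\gamma k_D=0$.

Let $\bar E=E/\R\gamma$, whose dual is $H_0$. Let $\bar\Sigma$ consist of the nonzero images in $\bar E$ of the members of $\Sigma$. We claim that $[D]\mapsto k_D$ defines a map $\cA(\bar\Sigma)\to\cA(\Sigma)$.

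Suppose $D_1$ and $D_2$ are adjacent along $\bar H\subset H_0$. Then $D_1^+$ and $D_2^+$ are separated exactly by the hyperplanes $H\neq H_0$ that contain $\bar H$. A minimal gallery crosses each of these once. So the product of the corresponding $\Pi_H$ kills $[D_1^+]-[D_2^+]$, and for the same reason it kills $[D_1^-]-[D_2^-]$. This product reduces to $\Pi_{\bar H}$ modulo $\gamma$, which proves the claim.

Finally, $\sH_\gamma+\sH_{-\gamma}$ is Lebesgue measure on $\R\gamma$. Hence the distribution attached to $k_D$ is $f\mapsto\sT_D(\bar f)$, where $\bar f$ is the function on $\bar E$ obtained by integrating $f$ along $\R\gamma$. The map $f\mapsto\bar f$ is surjective on test functions and commutes with differentiation. Therefore $\sum\bar P_D\sT_D=0$ on $\bar E$. By induction $\sum\bar P_D[D]=0$ in $\cA(\bar\Sigma)$, and the claim gives $a=0$.
\end{proof}

\begin{thebibliography}{99}

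\bibitem{BV}
D.~Barbasch and D.~A. Vogan, \emph{The local structure of characters}, J. Funct. Anal. \textbf{37} (1980), 27--55.

\bibitem{BGV}
N.~Berline, E.~Getzler, and M.~Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem{BW}
R.~Berman and D.~Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler--Ricci solitons}, arXiv:1401.8264.

\bibitem{Brylinski}
R.~Brylinski, \emph{Instantons and K\"ahler geometry of nilpotent orbits}, Representation Theories and Algebraic Geometry, Kluwer, 1998, pp.~85--125.

\bibitem{DPV}
C.~De Concini, C.~Procesi, and M.~Vergne, \emph{Infinitesimal index: cohomology computations}, Transform. Groups \textbf{16} (2011), 717--735.

\bibitem{DHV}
M.~Duflo, G.~Heckman, and M.~Vergne, \emph{Projection d'orbites, formule de Kirillov et formule de Blattner}, M\'em. Soc. Math. France \textbf{15} (1984), 65--128.

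\bibitem{GR}
H.~Grauert and R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. \textbf{65} (1956), 175--194.

\bibitem{GZ}
V.~Guedj and A.~Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, European Math. Soc., 2017.

\bibitem{JLLMZ}
D.~Jiang, D.~Liu, Z.~Luo, J.-J. Ma, and L.~Zhang, \emph{Arithmetic wavefront set and microlocal structure of Harish-Chandra character}, arXiv:2606.05735.

\bibitem{King}
D.~R. King, \emph{Projections of measures on nilpotent orbits and asymptotic multiplicities of $K$-types in rings of regular functions}, I, Pacific J. Math. \textbf{170} (1995); II, J. Funct. Anal. \textbf{138} (1996).

\bibitem{Kronheimer}
P.~B. Kronheimer, \emph{Instantons and the geometry of the nilpotent variety}, J. Differential Geom. \textbf{32} (1990), 473--490.

\bibitem{MPVZ}
S.~Mehdi, P.~Pand\v zi\'c, D.~A. Vogan, and R.~Zierau, \emph{Dirac index and associated cycles of Harish-Chandra modules}, arXiv:1712.04169.

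\bibitem{Rao}
R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. \textbf{96} (1972), 505--510.

\bibitem{SV}
W.~Schmid and K.~Vilonen, \emph{Characteristic cycles and wave front cycles of representations of reductive Lie groups}, Ann. of Math. \textbf{151} (2000), 1071--1118.

\bibitem{Sekiguchi}
J.~Sekiguchi, \emph{Remarks on real nilpotent orbits of a symmetric pair}, J. Math. Soc. Japan \textbf{39} (1987), 127--138.

\bibitem{Swann}
A.~Swann, \emph{HyperK\"ahler and quaternionic K\"ahler geometry}, Math. Ann. \textbf{289} (1991), 421--450.

\bibitem{Varadarajan}
V.~S. Varadarajan, \emph{Harmonic Analysis on Real Reductive Groups}, Lecture Notes in Math., vol.~576, Springer, 1977.

\bibitem{Vergne95}
M.~Vergne, \emph{Instantons et correspondance de Kostant--Sekiguchi}, C. R. Acad. Sci. Paris \textbf{320} (1995), 901--906.

\bibitem{Vergne98}
M.~Vergne, \emph{Quantization of algebraic cones and Vogan's conjecture}, Pacific J. Math. \textbf{182} (1998), 113--135.

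\bibitem{Vogan91}
D.~A. Vogan, \emph{Associated varieties and unipotent representations}, Harmonic Analysis on Reductive Groups, Progr. Math., vol.~101, Birkh\"auser, 1991, pp.~315--388.

\end{thebibliography}

\end{document}
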